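\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Conformal metric flows of order higher than the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $Q$-curvature flow of order $2s>n$ in dimension $n$. On $S^n$ we determine all pairs $(n,s)$ for which the flow converges from every initial metric. Singularities can form before the volume vanishes if and only if $(n-2)(2s-n)>4n$. On a closed three-manifold with positive scalar curvature and nonnegative $Q$-curvature, the fourth order flow converges from every metric in the conformal class.
\end{abstract}
\maketitle

\section{Introduction}
Ni and Zhu \cite{NZ1,NZ2,NZ3} introduced conformal metric flows of order two and four on the circle and proved their exponential convergence. In these equations the order exceeds the dimension. As a result the conformal factor has a negative exponent, the energy is indefinite, and the equation degenerates where the conformal factor is small. The same is true of the Paneitz operator in dimension three. This paper treats the regime in all dimensions and all orders.

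Let $(M,g_0)$ be a closed connected $n$-manifold. All integrals are taken with respect to its volume measure $\mu$, normalized by $\mu(M)=1$. For $s>n/2$ put
$$
k=s-\frac n2,\qquad q=1+\frac nk,
$$
and write conformal metrics as $g=u^{-2/k}g_0$ with $u$ smooth and positive. Let $P$ be the conformally covariant operator of order $2s$. On the round $S^n$, $n\ge1$, it is defined for every real $s$, and it multiplies spherical harmonics of degree $l$ by
\begin{equation}\label{eig}
\lambda_l=\frac{\Gamma(l+n+k)}{\Gamma(l-k)}.
\end{equation}
On a general manifold of odd dimension $n\ge3$ we take $s\in\mathbf N$, and $P$ is the GJMS operator \cite{GJMS,GZ}. Set
$$
Q=u^qPu,\quad E(u,v)=\int vPu,\quad E(u)=E(u,u),\quad V(u)=\int u^{1-q}.
$$
Then $V$ is the normalized volume of $g$, and $\overline Q=E/V$ is the mean of $Q$. The sign of $Q$ is that of \cite{NZ3}; Branson's curvature is $\mathcal Q=-Q/k$. The \emph{$Q$-curvature flow} $\partial_tg=\frac2kQg$ reads
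\begin{equation}\label{flow}
u_t=-u^{q+1}Pu,
\end{equation}
and the \emph{normalized flow} is
\begin{equation}\label{normal}
u_t=-(Q-\overline Q)u.
\end{equation}
For $M=S^1$ and $s=2$ this is the $4$-$Q$ flow of \cite{NZ3}, up to a change of time scale. We say that \eqref{normal} \emph{converges} if $u$ exists for all time and tends in $C^\infty$ to a positive function. The limit then has constant $Q$-curvature.

For $2s\le n$, convergence on the sphere was proved for the Yamabe flow by Ye \cite{Ye}, for $s<1$ by Jin and Xiong \cite{JX}, and on $S^4$ by Brendle \cite{BR1}; see also \cite{BR,MS}. For $s=2$ and $n\ge5$, Gursky and Malchiodi \cite{GM} introduced a non-local flow, whose convergence for arbitrary energy is due to Gong, Lee and Wei \cite{GLW}. For $2s>n$ the closest results are those of Ni and Zhu and a theorem of Chang and Wu \cite{CW}. The latter gives convergence of a fourth order flow on three-manifolds with strictly positive Paneitz operator, a hypothesis which excludes $S^3$.

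The variational problem for $2s>n$ is better understood. Yang and Zhu \cite{YZ}, Hang and Yang \cite{HY1}, Hang \cite{Ha}, and Frank, K\"onig and Tang \cite{FKT} showed that the round metric minimizes $E$ at fixed volume exactly when $k<2$ or $k\in\mathbf N$. The flow turns out to obey one further restriction.

\begin{theorem}\label{t1}
On $S^n$ the flow \eqref{normal} converges for every initial metric if and only if
\begin{equation}\label{range}
k\le2,\qquad\text{or}\qquad k\in\mathbf N\ \text{ and }\ (n-2)k\le2n.
\end{equation}
In these cases the convergence is exponential. If $k<2$, the limit is a round metric $c\,\Phi^*g_0$ with $\Phi$ a M\"obius transformation. If $k\in\mathbf N$, the limit of $u$ is a positive polynomial of degree at most $k$.
\end{theorem}

For integer $s$, \eqref{range} means that $2s\le n+4$, or $n=2$, or $(n,2s)$ is one of $(4,10)$, $(4,12)$, $(6,12)$. The inequality $(n-2)k\le2n$ is the exact threshold for the formation of singularities.

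\begin{theorem}\label{t2}
Let $[0,T)$ be the maximal interval of existence of a solution of \eqref{flow}.

{\rm(a)} Suppose that $(n-2)k\le2n$ and that
\begin{equation}\label{Z}
E(\phi)\ge0\quad\text{whenever }0\le\phi\in H^s\text{ and }\mu\{\phi=0\}>0.
\end{equation}
Then either $T=\infty$ or $V\to0$ as $t\to T$. Condition \eqref{Z} holds on $S^n$ for every $s$.

{\rm(b)} Suppose that $(n-2)k>2n$. On every $M$ there is a nonempty open set of initial data for which $T<\infty$, $u$ stays bounded in $H^s$, $V$ stays between positive constants, and $\min u\to0$ as $t\to T$. For these data \eqref{normal} also stops in finite time.
\end{theorem}

On general manifolds we use two conditions of Hang and Yang \cite{HY1}. Condition $\mathrm{NN}^+$ says that $E(\phi)\ge0$ for every nonnegative $\phi\in H^s$ which has a zero. Condition $\mathrm P^+$ says that $E(\phi)>0$ for every such $\phi\not\equiv0$.

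\begin{theorem}\label{t3}
Let $n\ge3$ be odd and let $2s=n+1$ or $2s=n+3$.

{\rm(a)} Under $\mathrm P^+$, the flow \eqref{normal} converges for every initial metric.

{\rm(b)} Condition $\mathrm{NN}^+$ holds if and only if every solution of \eqref{flow} either exists for all time or satisfies $\int u^{-q}\to0$ as $t\to T$. If $\mathrm{NN}^+$ fails, then \eqref{normal} fails to converge for some initial metric.
\end{theorem}

The last theorem is a three-dimensional counterpart of \cite{GLW}, for the local flow.

\begin{theorem}\label{t4}
Let $n=3$ and $s=2$. If $g_0$ has positive scalar curvature and $\mathcal Q\ge0$, then \eqref{normal} converges for every initial metric conformal to $g_0$.
\end{theorem}

No maximum principle is available, and in the setting of Theorem \ref{t2} the energy need not be bounded below at fixed volume \cite{FKT}. Our substitute is the identity in Lemma \ref{lid}. It bounds $\int u^{-q}$, which is one power better than the volume. This bound keeps $u$ away from zero precisely when $|x|^{-2q}$ is not locally integrable, that is, when $(n-2)k\le 2n$. We do not decide whether \eqref{normal} is always global for non-integer $k>2$ below this threshold. Nor do we decide convergence on non-spherical manifolds which satisfy $\mathrm{NN}^+$ but not $\mathrm P^+$.

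Section 2 contains the basic estimates and the proof of Theorem \ref{t2}(a). The singular solutions are constructed in Section 3. Theorem \ref{t1} is proved in Section 4, and Theorems \ref{t3} and \ref{t4} in Section 5. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Basic properties and existence up to extinction}
Let $A=(1-\Delta)^{1/2}$ and $\|u\|_r=\|A^ru\|_{L^2}$. Except in Lemma \ref{lsph}, this section and the next use only that $P$ is real and symmetric and that $P-A^{2s}$ has order $2s-1$. Thus $E$ is continuous and weakly lower semicontinuous on $H^s$, and
\begin{equation}\label{gar}
E(u)\ge\tfrac12\|u\|_s^2-C\|u\|_{L^1}^2.
\end{equation}
Since $s>n/2$, the embedding $H^s\subset C^0$ is compact.

If $u(t)$ solves \eqref{flow}, then
\begin{equation}\label{resc}
v=V^{\frac1{q-1}}u,\qquad d\tau=V^{-\frac{q+1}{q-1}}dt
\end{equation}
defines a solution $v(\tau)$ of \eqref{normal} with $V(v)=1$. Conversely, $\exp(-\int_0^\tau E(v))\,v$ solves \eqref{flow} after the inverse change of time. Multiplying $u$ by a constant only rescales time, so we always take $V=1$ in \eqref{normal}.

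Put $w=u^{-q}$. Along \eqref{flow}, direct differentiation gives
\begin{equation}\label{ev}
w_t=qPu,\qquad V'=(q-1)E,\qquad E'=-2\int u^{q+1}(Pu)^2.
\end{equation}
In particular $V$ is concave. If $T<\infty$, then $V$ is bounded and has a limit at $T$. Along \eqref{normal},
\begin{equation}\label{evn}
V'=0,\qquad E'=-2G,\qquad G(u):=\int(Q-\overline Q)^2u^{1-q}.
\end{equation}

Let $K_\Lambda$ be the set of smooth $u$ with $u\ge1/\Lambda$ and $\|u\|_s\le\Lambda$.

\begin{proposition}\label{ploc}
For every $\Lambda$ there are $\delta>0$ and $\Lambda'$ with the following property. For $u_0\in K_\Lambda$, each of \eqref{flow} and \eqref{normal} has a unique smooth solution on $[0,\delta]$. It stays in $K_{\Lambda'}$, and $\|u(t)\|_r\le C(r,t_0,\Lambda)$ for all $r$ and $0<t_0\le t\le\delta$.
\end{proposition}

\begin{proof}
By \eqref{resc} it suffices to treat \eqref{flow}. Choose a smooth positive function $a$ on $\mathbf R$, constant outside a compact set, such that $a(y)=y^{q+1}$ within distance $1/(2\Lambda)$ of all values taken by functions in $K_\Lambda$. Let $\Pi$ be a finite rank spectral projection of $\Delta$, and solve
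$$
u_t=-\Pi(a(u)Pu),\qquad u(0)=\Pi u_0.
$$
For an integer $j\ge0$ put $r=2j+2s$. Then
$$
\tfrac12\tfrac d{dt}\|u\|_{2j+s}^2=-\int A^{2j}(aPu)\,A^ru
\le-c\|u\|_r^2+\big(C\|u\|_{r-1}+\|[A^{2j},a]Pu\|_0\big)\|u\|_r.
$$
For $j=0$ there is no commutator. Interpolation and Gronwall's lemma bound $\|u\|_s$ on $[0,1]$, and also $\int_0^1\|u_t\|_0^2$. Interpolating again, $\|u(t)-u(0)\|_{L^\infty}\le Ct^\gamma$ for some $\gamma>0$.

For $j\ge1$ the commutator is a sum of terms $\nabla^ia*\nabla^lPu$ with $i\ge1$ and $i+l\le2j$. Let $\beta=\frac12\min(k,1)$. We use the product rule $H^{n/2}\cdot H^\beta\subset L^2$, Moser's estimate $\|a(u)\|_\rho\le C(1+\|u\|_\rho)$ \cite[Chapter 13]{Ta}, and interpolation between $H^s$ and $H^r$. They bound each term in $L^2$ by
$$
C(1+\|u\|_{i+n/2})\|u\|_{l+2s+\beta}\le C(1+\|u\|_r)^\kappa,\qquad
\kappa=\frac{(i-k)_++l+\beta+s}{2j+s}<1.
$$
Hence $y=\|u\|_{2j+s}^2$ satisfies
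$$
y'\le C-c\|u\|_r^2\le C-cy^{1+s/(2j)}.
$$
So $y\le\max(y(0),C)$ and $y\le C(1+t^{-2j/s})$. These bounds do not depend on $\Pi$. Letting $\Pi$ tend to the identity, we obtain a smooth solution of $u_t=-a(u)Pu$. It solves \eqref{flow} as long as $Ct^\gamma\le1/(2\Lambda)$. Uniqueness follows from the $j=0$ estimate applied to the difference of two solutions.
\end{proof}

Consequently, if $T<\infty$, there is no sequence $t_j\to T$ with $u(t_j)$ in a fixed $K_\Lambda$.

The next lemma is the main a priori estimate. Integration in time is a familiar device for the porous medium equation. The point here is that every term in the resulting identity is positive, whatever the spectrum of $P$.

\begin{lemma}\label{lid}
Let $u$ solve \eqref{flow} and let $U(t)=\int_0^tu\,d\tau$. Then
\begin{equation}\label{id}
\int\big(w(t)+w(0)\big)U(t)=2\int_0^tV\,d\tau.
\end{equation}
If $T<\infty$, then $\int_0^T\|u\|_{L^1}dt<\infty$, and $\int w(t)$ has a finite limit as $t\to T$.
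\end{lemma}

\begin{proof}
By \eqref{ev}, $qPU=w-w(0)$. The derivative of the left side of \eqref{id} is therefore
$$
q\int UPu+\int(w+w(0))u=\int(w-w(0))u+\int(w+w(0))u=2V.
$$
This proves \eqref{id}. Since $w(0)\ge c$, it bounds $\|U\|_{L^1}$. Finally, $|\frac d{dt}\int w|=q|\int uP1|\le C\|u\|_{L^1}$.
\end{proof}

\begin{lemma}\label{llow}
Let $u>0$ and $\|u\|_s\le\Lambda$. Then $u\ge c(\Lambda)$ in each of the following cases:

{\rm(i)} $(n-2)k\le2n$ and $\int u^{-q}\le\Lambda$;

{\rm(ii)} $k\in(0,1)\cup(1,2)$ and $V(u)\le\Lambda$.
\end{lemma}

\begin{proof}
Let $m=\min u$, and let $d$ be the distance to a minimum point. The gradient vanishes there, so the Sobolev embedding gives $u\le m+Cd^\beta$. We may take $\beta=2$ if $k>2$, $\beta=k$ if $k\in(0,1)\cup(1,2)$, and any $\beta<k$ if $k\in\{1,2\}$. Note that $kq>n$, and that $2q\ge n$ is equivalent to $(n-2)k\le2n$. So in case (i) we can arrange $\beta q\ge n$. In case (ii), $\beta(q-1)=n$. In both cases the given integral would tend to infinity as $m\to0$.
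\end{proof}

\begin{lemma}\label{lblow}
Let $u_j>0$ satisfy $E(u_j)\le C$, $V(u_j)\ge c$ and $\|u_j\|_s\to\infty$. Then a subsequence of $u_j/\|u_j\|_s$ converges, uniformly and weakly in $H^s$, to a function $\bar u\ge0$. This function has a zero, $\bar u\not\equiv0$, and $E(\bar u)\le0$. If also $\int u_j^{-q}\le C$, then $\mu\{\bar u=0\}>0$.
\end{lemma}

\begin{proof}
By \eqref{gar}, $\|\bar u\|_{L^1}>0$, and by lower semicontinuity $E(\bar u)\le0$. Since $V(u_j)\ge c$, the minimum of $u_j$ is bounded, so $\bar u$ has a zero. For $L>0$, H\"older's inequality gives
$$
V(u_j)\le L^{1-q}+\mu\{u_j\le L\}^{1/q}\Big(\int u_j^{-q}\Big)^{(q-1)/q}.
$$
If the last integral is bounded, then $\mu\{u_j\le L\}\ge c$ for a large fixed $L$. Hence $\mu\{\bar u\le\varepsilon\}\ge c$ for every $\varepsilon>0$.
\end{proof}

For $k<2$ the next lemma is due to Frank, K\"onig and Tang \cite{FKT}.

\begin{lemma}\label{lsph}
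Let $\phi\in H^s(S^n)$ vanish at a point $\xi$, together with its derivatives of order less than $k$. Then $E(\phi)\ge0$. In particular \eqref{Z} holds on $S^n$.
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is smooth and vanishes near $\xi$. In stereographic coordinates with $\xi$ at infinity, $\tilde\phi=(\frac{1+|x|^2}2)^k\phi$ belongs to $C_c^\infty(\mathbf R^n)$, and
$$
|S^n|\,E(\phi)=\int_{\mathbf R^n}|(-\Delta)^{s/2}\tilde\phi|^2dx\ge0.
$$
This formula is classical for $0<s<n/2$. It holds for all $s>0$, because for fixed $\tilde\phi$ both sides are analytic in $s$.

An element of $H^{-s}$ which annihilates all such functions is supported at $\xi$. It is therefore a combination of derivatives of $\delta_\xi$ of order less than $k$. By the Hahn--Banach theorem, the $\phi$ of the statement is an $H^s$ limit of smooth functions vanishing near $\xi$. So $E(\phi)\ge0$.

Finally, the gradient of a $C^1$ function vanishes almost everywhere on its zero set. By induction, a suitable $\xi$ exists whenever $\mu\{\phi=0\}>0$.
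\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}{\rm(a)}]
Suppose that $T<\infty$ and that $V$ has a positive limit. By Lemma \ref{lid}, $\int w\le C$. Lemma \ref{llow}(i) and Proposition \ref{ploc} then force $\|u(t)\|_s\to\infty$. Apply Lemma \ref{lblow} to $u_j=u(t_j)$ with $t_j\to T$. The limit $\bar u$ vanishes on a set of positive measure, so $E(\bar u)=0$ by \eqref{Z}.

Let $\phi\ge0$ be smooth, with support of measure less than $\mu\{\bar u=0\}$. Then \eqref{Z} applies to $\bar u+\varepsilon\phi$, and letting $\varepsilon\downarrow0$ gives $E(\bar u,\phi)\ge0$. By a partition of unity this holds for every smooth $\phi\ge0$. Hence
$$
\frac d{dt}\int w\bar u=qE(\bar u,u)\ge0,\qquad\text{so}\qquad\int w(t)\bar u\ge\int w(0)\bar u>0.
$$
On the other hand,
$$
\int w(t_j)\bar u\le\frac{V(u_j)}{\|u_j\|_s}+\Big\|\bar u-\frac{u_j}{\|u_j\|_s}\Big\|_{L^\infty}\int w(t_j)\to0.
$$
This is a contradiction.
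\end{proof}

\section{Finite time singularities}
In this section we prove Theorem \ref{t2}(b). The hypothesis implies that $k>2$ and $2q<n$. Fix $p\in M$ and a smooth function $\phi$, positive away from $p$ and equal to $d(p,\cdot)^2$ near $p$. Then $\phi^{-q}$ is integrable.

We shall start the flow with $w$ close to $\phi^{-q}$ plus an atom at $p$. A long-lived solution would become regular while still carrying the atom, which is impossible. Atoms of this kind are known from stationary states of fast diffusion equations \cite{CDFL}.

Define the relative entropy
$$
D(u)=\int h(u,\phi),\qquad h(u,\phi)=\frac{q-1}q\,\phi u^{-q}+\frac1q\,\phi^{1-q}-u^{1-q}.
$$
By Young's inequality $h\ge0$, with equality only where $u=\phi$. Moreover $h\ge c$ where $u\ge2\max\phi$. For $\varepsilon>0$ consider the open set
$$
\mathcal O_\varepsilon=\Big\{u>0:\ D(u)<\varepsilon,\ \int u^{-q}>\int\phi^{-q}+1\Big\}.
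$$
It is not empty. Indeed, let $u^{-q}=(\phi+r)^{-q}+\eta_r$, where $\eta_r\ge0$ is smooth, is supported in $B_r(p)$, and has integral $2$. As $r\to0$ we have $\int u^{-q}\to\int\phi^{-q}+2$, and
$$
D(u)\le2r^2+\int\phi^{1-q}-\int(\phi+r)^{1-q}\to0.
$$

\begin{lemma}\label{lent}
If $\varepsilon$ is small and $u(0)\in\mathcal O_\varepsilon$, then for $t<T$ with $t\le\varepsilon$ the solution of \eqref{flow} satisfies
\begin{equation}\label{ent}
E(u)\ge\tfrac14\|u\|_s^2-C,\qquad D(u(t))+\int_0^t\|u\|_s^2\,d\tau\le C\varepsilon,
\end{equation}
where $C$ is independent of $\varepsilon$ and $u(0)$.
\end{lemma}

\begin{proof}
Since $\mu\{u\ge2\max\phi\}\le CD(u)$, we have
$$
\|u\|_{L^1}\le2\max\phi+CD(u)\|u\|_s.
$$
By \eqref{gar} there is $\varepsilon_0>0$ such that the first inequality in \eqref{ent} holds whenever $D\le\varepsilon_0$. As long as this is the case, \eqref{ev} gives
$$
D'=(q-1)\big(E(\phi,u)-E(u)\big)\le C_1-c\|u\|_s^2.
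$$
If $(1+C_1)\varepsilon<\varepsilon_0$, then $D$ cannot reach $\varepsilon_0$ by time $\varepsilon$. Integration gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}{\rm(b)}]
We claim that if $\varepsilon$ is small, then $T\le\varepsilon$ for all data in $\mathcal O_\varepsilon$. Otherwise there are $\varepsilon_j\to0$ and solutions with data in $\mathcal O_{\varepsilon_j}$ which exist on $[0,\varepsilon_j]$. By \eqref{ent} and $|\frac d{dt}\int w|\le C\|u\|_s$, at some time in this interval the $j$-th solution is a function $u_j$ with
\begin{equation}\label{atom}
\|u_j\|_s\le C,\qquad D(u_j)\le C\varepsilon_j,\qquad\int u_j^{-q}\ge\int\phi^{-q}+1-C\varepsilon_j.
\end{equation}
Since $k>2$, a subsequence converges in $C^2$. By Fatou's lemma applied to $h$, the limit is $\phi$.

For large $j$, therefore, $u_j$ is uniformly convex in a fixed coordinate ball about $p$, with an interior minimum at some point $x_j$. Since $u_j>0$, it follows that $u_j\ge c|x-x_j|^2$ in this ball. As $2q<n$, the functions $u_j^{-q}$ are uniformly integrable. Hence $\int u_j^{-q}\to\int\phi^{-q}$, which contradicts \eqref{atom}. The claim is proved.

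Now \eqref{ent} holds on all of $[0,T)$. Since $E$ decreases, $u$ is bounded in $H^s$, and Proposition \ref{ploc} gives $\min u\to0$. The volume is bounded above by concavity, and it is bounded below because $u$ is bounded. By \eqref{resc}, the normalized flow degenerates in finite time as well.
\end{proof}

\section{Exponential convergence of the flow on $S^n$}
For a M\"obius transformation $\Phi$ with Jacobian $J_\Phi$, put $u_\Phi=J_\Phi^{-k/n}u\circ\Phi$. Then $Pu_\Phi=J_\Phi^{1+k/n}(Pu)\circ\Phi$; see \cite{FKT}. So $u\mapsto u_\Phi$ replaces $Q$ by $Q\circ\Phi$, preserves $V$, $E$ and $G$, and maps solutions of the flows to solutions.

For $k\notin\mathbf N$ no $\lambda_l$ vanishes, and \eqref{eig} gives
\begin{equation}\label{rec}
\lambda_{l+1}=\frac{l+n+k}{l-k}\,\lambda_l,\qquad\lambda_1=-q\lambda_0.
\end{equation}
If $0<k<1$, then $\lambda_0<0<\lambda_1<\lambda_2<\cdots$. If $1<k<2$, then $\lambda_1<0$ and all other $\lambda_l$ are positive.

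We first recall the classification of steady states, as in \cite{Ha,FKT}.

\begin{lemma}\label{lcl}
Let $k\notin\mathbf N$. If $u$ is smooth and positive, $V(u)=1$ and $Q$ is constant, then $u=1_\Phi$ for some $\Phi$. Thus $E(u)=\lambda_0$, and $u(\xi)=c(1-\zeta\cdot\xi)^k$ with $|\zeta|<1$.
\end{lemma}

\begin{proof}
By the Funk--Hecke formula, the kernel of $P^{-1}$ is a constant multiple of $|\xi-\eta|^{2k}$. So in stereographic coordinates a positive multiple $v$ of $(1+|x|^2)^ku$ solves
$$
v(x)=\int_{\mathbf R^n}|x-y|^{2k}v(y)^{-1-n/k}dy.
$$
By a theorem of Li \cite[Theorem 1.5]{Li}, every positive solution of this equation has the form $a(b+|x-x_0|^2)^k$.
\end{proof}

Call $u$ \emph{balanced} if $\int u\,\xi_i=0$ for $i=1,\dots,n+1$. This is the normalization used on the circle in \cite{NZ1,NZ3}.

\begin{lemma}\label{lbal}
For every smooth positive $u$, some $u_\Phi$ is balanced. If $k\in(0,1)\cup(1,2)$ and $E_0\in\mathbf R$, then all balanced $u$ with $V(u)=1$ and $E(u)\le E_0$ lie in one set $K_\Lambda$.
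\end{lemma}

\begin{proof}
The integral $\int u_\Phi=\int u\,J_{\Phi^{-1}}^{1+k/n}$ tends to infinity as $\Phi$ leaves compact sets, because the Jacobians have integral one and concentrate. So it attains its minimum. Varying along the conformal vector fields $\nabla\xi_i$ shows that the minimizing $u_\Phi$ is balanced.

For the second assertion, Lemma \ref{llow}(ii) reduces us to bounding $\|u\|_s$. If there is no bound, Lemma \ref{lblow} gives a balanced $\bar u\not\equiv0$ with $E(\bar u)\le0$ and $\bar u(\xi)=0$ for some $\xi$. For $1<k<2$ this is impossible, since $E$ is positive definite on balanced functions.

For $0<k<1$, Lemma \ref{lsph} shows that $\bar u$ minimizes $E$ on the hyperplane $\{\phi(\xi)=0\}$. Hence $E(\bar u,\phi)=b\,\phi(\xi)$ for some constant $b$ and all $\phi$. Taking $\phi(\eta)=\xi\cdot\eta$, we get $b=\lambda_1\int\bar u\phi=0$. So $P\bar u=0$ and $\bar u\equiv0$, a contradiction.
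\end{proof}

\begin{lemma}\label{lgrad}
Let $k\in(0,1)\cup(1,2)$. If $V(u)=1$ and $E(u)\le E_0$, then
$$
|E(u)-\lambda_0|\le C(E_0)\,G(u).
$$
\end{lemma}

\begin{proof}
Suppose that $|E(u_j)-\lambda_0|>jG(u_j)$ for a sequence of such functions. We may assume that $u_j$ is balanced, so that $u_j\in K_\Lambda$. Then $E(u_j)$ is bounded and $G(u_j)\to0$. Put
$$
R_j=Pu_j-E(u_j)u_j^{-q},\qquad\text{so that}\qquad\|R_j\|_0^2\le CG(u_j).
$$
By ellipticity $u_j$ is bounded in $H^{2s}$. A subsequence converges in $H^s$ to a positive solution of $Pu=E(u)u^{-q}$, which is smooth by elliptic regularity. The limit is balanced, so $\zeta=0$ in Lemma \ref{lcl}, and the limit is $1$.

Write $u_j=1+f$. The condition $V=1$ gives $\int f=O(\|f\|_s^2)$. Hence
$$
E(u_j)-\lambda_0=O(\|f\|_s^2),\qquad R_j=(P-\lambda_1)f+O(\|f\|_s^2)\ \text{ in }L^2,
$$
where we used $q\lambda_0=-\lambda_1$. The function $f$ has no component of degree one, and $|\lambda_l-\lambda_1|\ge c(1+l)^{2s}$ for $l\ne1$. So $\|f\|_s\le C\|R_j\|_0$ for large $j$. It follows that $|E(u_j)-\lambda_0|\le CG(u_j)$, a contradiction.
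\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Case 1: $k\in(0,1)\cup(1,2)$.} Let $u$ solve \eqref{normal}. By Lemma \ref{lbal}, for each $t$ there is $\Phi(t)$ with $u(t)_{\Phi(t)}\in K_\Lambda$, where $\Lambda$ is fixed. In particular $E$ is bounded. Apply Proposition \ref{ploc} with initial value $u(t)_{\Phi(t)}$. It shows that the flow is global, and that the functions $u(t+\delta)_{\Phi(t)}$ are bounded in $C^\infty$ and uniformly positive. By interpolation and M\"obius invariance,
\begin{equation}\label{inf}
\|Q-\overline Q\|_{L^\infty}\le CG^{1/4}\qquad\text{for }t\ge\delta.
\end{equation}

By \eqref{evn} and Lemma \ref{lgrad}, $E'\le-c|E-\lambda_0|$. Since $E$ is bounded, this forces $0\le E-\lambda_0\le Ce^{-ct}$. Hence $\int_t^{t+1}G\le Ce^{-ct}$. By \eqref{inf} and H\"older's inequality,
$$
\int_t^{t+1}\|\partial_\tau\log u\|_{L^\infty}d\tau\le Ce^{-ct}.
$$
So $\log u$ converges uniformly, at an exponential rate. By \eqref{gar}, $u(t)$ itself now stays in some $K_\Lambda$, and it is therefore bounded in $C^\infty$. Interpolation gives exponential convergence in every $C^l$. The limit has $G=0$, and it is round by Lemma \ref{lcl}.

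\emph{Case 2: $k\in\mathbf N$ and $(n-2)k\le2n$.} This includes $k=1$ and $k=2$. Here $P\ge0$, and $\ker P$ consists of the polynomials of degree at most $k$. Let $u$ solve \eqref{flow}. By \eqref{ev}, $\int w$ is constant and $V$ is nondecreasing.

If $\|u\|_s$ were unbounded, Lemma \ref{lblow} would give a nonzero polynomial on $S^n$ vanishing on a set of positive measure. So $\|u\|_s$ is bounded, and $u(t)\in K_\Lambda$ by Lemma \ref{llow}(i). Thus the flow is global and bounded in $C^\infty$. Moreover
$$
E'\le-c\|Pu\|_0^2\le-cE.
$$
Hence the component of $u$ orthogonal to $\ker P$ decays exponentially in $H^s$, and by interpolation in every $C^l$. The same is then true of $u_t=-u^{q+1}Pu$. So $u$ converges exponentially to a positive element of $\ker P$, and \eqref{resc} transfers this to \eqref{normal}. For $k=1$ the limit is a positive affine function, which gives a round metric.

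\emph{Case 3: $k>2$ and $k\notin\mathbf N$.} We use the instability found in \cite{Ha,FKT}. By \eqref{rec}, $\lambda_2/\lambda_1<-1$ and $\lambda_3/\lambda_2<-1$. So $\lambda_l<\lambda_1$ for $l=2$ or for $l=3$. Let $Y$ be a spherical harmonic of that degree with $\int Y^2=1$. The scale invariant energy
$$
F(u)=E(u)\,V(u)^{2/(q-1)}
$$
satisfies $F(1+\varepsilon Y)=\lambda_0+\varepsilon^2(\lambda_l-\lambda_1)+O(\varepsilon^3)$. This is less than $\lambda_0$ for small $\varepsilon\neq0$. The flow decreases $F$, while every steady state has $F=\lambda_0$ by Lemma \ref{lcl}. So the flow starting from $1+\varepsilon Y$ does not converge.

\emph{Case 4: $(n-2)k>2n$.} The flow can stop in finite time, by Theorem \ref{t2}(b).
\end{proof}

\section{Convergence of the flow in odd dimensions}
In this section $P$ is a differential operator and $k\in\{\frac12,\frac32\}$.

\begin{proof}[Proof of Theorem \ref{t3}{\rm(a)}]
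By $\mathrm P^+$ and Lemma \ref{lblow}, $\|u\|_s$ is bounded along \eqref{normal}. By Lemma \ref{llow}(ii) and Proposition \ref{ploc}, the flow is global, uniformly positive and bounded in $C^\infty$. Let $E_\infty=\lim E$.

We finish by Simon's method \cite{Si}. The functional $F$ is analytic on the open set of positive functions in $H^s$. Its Hessian $H^s\to H^{-s}$ is a compact perturbation of an isomorphism. For such a functional, the \L ojasiewicz--Simon inequality \cite[Theorem 1]{FM} states that near each critical point $v$ one has
$$
|F(u)-F(v)|^\theta\le C\|F'(u)\|_{-s}
$$
with some $\theta\in[\frac12,1)$. Near a non-critical point this is trivially true.

When $V=1$ we have $F'(u)=2(Pu-Eu^{-q})$, so $\|F'(u)\|_{-s}\le CG^{1/2}$ along the flow. The set of limit points of the flow is compact, and $F=E_\infty$ on it. A finite covering therefore gives $(E-E_\infty)^\theta\le CG^{1/2}$ for all large $t$. Unless the flow becomes stationary, it follows that
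$$
-\frac d{dt}(E-E_\infty)^{1-\theta}\ge cG^{1/2}\ge c\|u_t\|_0.
$$
So $u$ converges in $L^2$, and hence in $C^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}{\rm(b)}]
Assume $\mathrm{NN}^+$, and let $u$ solve \eqref{flow} with $T<\infty$. By Theorem \ref{t2}(a), $V\to0$. Suppose that the limit of $\int w$ is positive. Then $m=\min u$ satisfies $m\le V/\int w\le CV$. Since $E(u-m)\ge0$,
$$
E(u)=E(u-m)+2m\int uP1-m^2E(1)\ge-Cm\|u\|_{L^1}\ge-CV\|u\|_{L^1}.
$$
So $(\log V)'\ge-C\|u\|_{L^1}$, and the right side is integrable by Lemma \ref{lid}. This contradicts $V\to0$.

Now suppose that $\mathrm{NN}^+$ fails. Take $\phi\ge0$ with $\phi(p)=0$ and $E(\phi)<0$. We first arrange that $\phi$ vanishes on a ball. By the Sobolev embedding, $\phi\le Cd(p,\cdot)^k$, so $\|\phi\|_{L^2(B_{2r})}\le Cr^s$. Let $\eta_r$ be a standard cutoff, equal to $1$ on $B_r(p)$ and supported in $B_{2r}(p)$. Interpolation on $B_{2r}$ gives
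$$
\|\eta_r\phi\|_s\le C\big(\|\phi\|_s+r^{-s}\|\phi\|_{L^2(B_{2r})}\big)\le C.
$$
Thus $(1-\eta_r)\phi\to\phi$ weakly in $H^s$. By Mazur's lemma and mollification, we may assume that $\phi\ge0$ is smooth, vanishes on a ball $B$, and has $E(\phi)<0$.

Start \eqref{flow} at $u_0=1+\phi/\varepsilon$. For small $\varepsilon$ we have $V(u_0)\le1$ and $E(u_0)\le-c\varepsilon^{-2}$. By \eqref{ev}, $V\le1$ and $T\le C\varepsilon^2$. Since $w(0)=1$ on $B$, identity \eqref{id} gives $\int_BU\le C\varepsilon^2$. Fix $0\le\chi\in C_c^\infty(B)$ with $\int\chi=1$. As $P\chi$ is supported in $B$,
$$
\int\chi\,w(t)=1+q\int UP\chi\ge1-C\varepsilon^2\qquad\text{for all }t<T.
$$
So for small $\varepsilon$ we have $T<\infty$ and $\int w\ge c$.

Suppose that the corresponding normalized solution $v$ is global. Then $V\to0$ by \eqref{resc}, and $\int v^{-q}=V^{-q/(q-1)}\int w\to\infty$. Hence $v$ does not converge.
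\end{proof}

Now let $n=3$ and $s=2$. Let $J$ be one quarter of the scalar curvature of $g_0$, and let $B$ be its traceless Ricci tensor. Then $\mathcal Q=-\Delta J-2|B|^2+\frac56J^2$, $P1=-\frac12\mathcal Q$, and
$$
E(\phi)=E_*(\phi)-\frac12\int\mathcal Q\phi^2,\qquad
E_*(\phi)=\int\Big((\Delta\phi)^2-4B(\nabla\phi,\nabla\phi)-\frac13J|\nabla\phi|^2\Big).
$$
We use the following theorem of Hang and Yang \cite{HY2,HY3}. If $J>0$, $\mathcal Q\ge0$ and $\mathcal Q\not\equiv0$, then $P$ is invertible and its Green function $\mathcal G$ is nonpositive. Moreover $\mathcal G(p,p)<0$ for every $p$, unless $M$ is conformal to the round sphere.

The next lemma is only a tool here, and no priority is claimed for it. The first part of its proof adapts an argument of Gursky \cite{Gu} and of Gursky and Malchiodi \cite{GM}.

\begin{lemma}\label{l3}
If $J>0$, $\mathcal Q\ge0$ and $M$ is not conformal to the round $S^3$, then $\mathrm P^+$ holds.
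\end{lemma}

\begin{proof}
We first show that $E_*$ is positive on nonconstant functions. For smooth $\phi$ put $f=|\nabla\phi|$ and
$$
X=\int B(\nabla\phi,\nabla\phi),\qquad Z=\int Jf^2,\qquad Y=\int J^2|\nabla(f/J)|^2.
$$
Multiplying $\mathcal Q\ge0$ by $f^2/J$ and integrating by parts, we get
$$
\int\frac{2|B|^2}Jf^2\le\int|\nabla f|^2-Y+\frac56Z.
$$
The eigenvalues of a traceless symmetric $3\times3$ matrix are at most $\sqrt{2/3}$ times its norm in absolute value. So $4B(\nabla\phi,\nabla\phi)\le(2|B|^2/J+\frac43J)f^2$, and
\begin{equation}\label{x}
4X\le\int|\nabla f|^2-Y+\frac{13}6Z.
\end{equation}
Let $S$ be the traceless Hessian of $\phi$. The same eigenvalue bound gives
$$
|\nabla f|^2\le\Big(\sqrt{2/3}\,|S|+\tfrac13|\Delta\phi|\Big)^2\le2|S|^2+\tfrac16(\Delta\phi)^2.
$$
By Bochner's formula, $\int|S|^2=\frac23\int(\Delta\phi)^2-X-\frac43Z$. Substituting in \eqref{x}, we obtain
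$$
Y\le\frac32\int(\Delta\phi)^2-6X-\frac12Z=\frac32E_*(\phi).
$$
So $E_*\ge0$ on $H^2$. If $E_*(\phi)=0$, then $\phi$ is a minimizer, and so it is smooth. Also $Y=0$, so $f/J$ is constant. This constant is zero, because $f$ vanishes at a maximum of $\phi$. Hence $\phi$ is constant. If $\mathcal Q\equiv0$, the lemma follows.

Let $\mathcal Q\not\equiv0$, and let $H=\{\phi\in H^2:\int\mathcal Q\phi=0\}$. By \eqref{gar} and compactness, $E_*$ is coercive on $H$. So it attains a minimum $\nu>0$ on $H\cap\{\int\mathcal Q\phi^2=2\}$. The minimizer satisfies $P\phi=\frac{\nu-1}2\mathcal Q\phi$; the multiplier of the linear constraint vanishes, as one sees by integrating. Thus
$$
\phi=(1-\nu)\int|\mathcal G(\cdot,y)|\,\tfrac12\mathcal Q(y)\phi(y),\qquad
1=\int|\mathcal G(\cdot,y)|\,\tfrac12\mathcal Q(y).
$$
Taking sup norms gives $|1-\nu|\ge1$, so $\nu\ge2$. Hence $E\ge\frac12E_*$ on $H$, and $E$ is positive definite on this hyperplane.

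Finally, suppose that $\phi\not\equiv0$, $\phi(p)=0$ and $E(\phi)\le0$. The function $\mathcal G_p=\mathcal G(p,\cdot)$ belongs to $H^2$, and
$$
E(\mathcal G_p)=\mathcal G(p,p)<0,\qquad E(\mathcal G_p,\phi)=\phi(p)=0.
$$
So $\phi$ and $\mathcal G_p$ span a plane on which $E\le0$. This plane contains a nonzero element of $H$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
If $M$ is conformal to the round sphere, apply Theorem \ref{t1} with $k=\frac12$. Otherwise apply Lemma \ref{l3} and Theorem \ref{t3}(a).
\end{proof}

\end{document}
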